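\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, stmaryrd, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\gotho}{\mathfrak{o}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}

\DeclareMathOperator{\diag}{diag}
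\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Good formal structures on surfaces via an indicial equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an elementary proof of Kedlaya's theorem, conjectured by Sabbah,
that a formal flat meromorphic connection on an algebraic or complex analytic
surface acquires a good formal structure after point blowups.
The only result on differential modules that we assume is the
Hukuhara-Levelt-Turrittin theorem in one variable.
An indicial equation along a vector field of irrational slope yields a
sufficient condition for a good decomposition. This condition is then reached
by induction on a nonnegative integer, which also bounds the number of blowups.
\end{abstract}

\section*{Introduction}

A linear differential system in one variable splits, formally and after
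ramification, into regular systems twisted by exponentials. This is the
Hukuhara-Levelt-Turrittin theorem. For a flat meromorphic connection on a
surface, the same splitting holds at a general point of the polar divisor,
but it can break down at isolated \emph{turning points}.
Sabbah \cite[Conjecture~I.2.5.1]{sabbah} conjectured that these can be removed
by blowing up, and proved this in rank at most~5.
Mochizuki \cite{mochizuki1} settled the case of algebraic connections by
reduction modulo $p$. Kedlaya \cite[Theorem~6.4.1]{kedlaya1} proved the
conjecture in general, for formal connections on both algebraic and analytic
surfaces.

Kedlaya's proof studies irregularity as a function on a space of valuations.
It rests on the variation and decomposition theorems of \cite{kedlaya-xiao}
for nonarchimedean polyannuli, a descent through Robba rings, and a finiteness
theorem for subharmonic functions on the Berkovich disc.
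The purpose of this paper is to prove the same theorem without these tools.
We use the one-variable theorem, Puiseux's theorem, and calculations with
matrices of power series. The argument has two parts, which we describe in turn
before discussing its relation to earlier work.

\subsection{The local criterion}

In \S\ref{sec:fields} and \S\ref{sec:criterion}, we consider a flat connection
$M$ over $\CC\llbracket x,y\rrbracket[x^{-1},y^{-1}]$ or
$\CC\llbracket x,y\rrbracket[x^{-1}]$. Multiply together its nonzero exponential
factors along $x=0$, and write the leading term of the product as
$\sigma_x(y)x^{-a_x}$. Define $a_y$ in the same way along $y=0$, and put
\[
\mu_x(M) = \ord_y(\sigma_x) + a_y.
\]
We show that $\mu_x(M) \geq 0$, and that $M$ has a good decomposition after
ramification whenever $\mu_x(M \oplus \End(M)) = 0$.

Both facts come from one determinant. Put $\theta = x\del_x + \lambda y \del_y$
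with $\lambda$ irrational. We write the equation of horizontal sections along
$\theta$ as $Q\theta(f) + Pf = 0$, with $P$ and $Q$ free of poles, in such a way
that $\mu_x(M)$ is the order of vanishing of a coefficient of
$\det(TQ+P)|_{x=0}$. If this order is zero, the equation has a nonzero indicial
polynomial at the origin. As in the method of Frobenius, this bounds the
exponents occurring in any solution. Applied to $\End(M)$, it shows that the
projectors of the one-variable decomposition extend across the origin.

\subsection{Application to surfaces}

In \S\ref{sec:surfaces}, we follow the nonnegative integer
$c = a_x\mu_x + a_y\mu_y$ through a blowup. Let $\delta$ be the sum of the
numbers $\mu$ attached to the exceptional curve at its various points.
Since a rational function on the projective line has as many zeros as poles,
the values of $c$ at these points add up to $c - \delta^2$.
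Thus either $c$ drops, or $\delta = 0$ and the criterion applies along the whole
exceptional curve. This proves the local theorem, with at most $c$ blowups.
We also deduce from the indicial equation the existence of good formal
structures at general points of the divisor, which \cite{kedlaya1} quotes from
\cite{sabbah}.

\subsection{Further remarks}

Several of our ingredients come from earlier work. From \cite[\S 4]{kedlaya1} we
keep the plan of imposing a numerical condition on $M$ and $\End(M)$, extending
projectors as horizontal sections of $\End(M)$, and recovering the exponential
factors by termwise integration. The closest antecedent of our geometric
argument is the work of Andr\'e \cite{andre}. He forms effective divisors from
leading coefficients of exponential factors, and analyzes them on exceptional
curves to prove semicontinuity of irregularity. He also gives a criterion for
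decomposition at smooth points of the polar divisor, and treats crossing points
after toric blowups. In rank one, blowing up the zeros of a leading coefficient
goes back to Kato \cite{kato}.

The pairs of lattices behind $P$ and $Q$ are modeled on those of Deligne
\cite[Lemme~II.6.21]{deligne}. We extend them from the generic points of the
divisor in the manner of Malgrange \cite{malgrange} and
\cite[Lemma~4.1.2]{kedlaya1}. Mochizuki \cite[\S 2.2]{mochizuki1} also reads
exponential factors from the characteristic polynomial of a connection matrix.
The inequality $\delta \geq 0$ is the nefness of the irregularity b-divisor,
which \cite{kedlaya3} obtains using the resolution of turning points; closely
related numbers are studied by Hu and Teyssier \cite{hu-teyssier}.
What we believe to be new is the indicial argument of
Proposition~\ref{P:indicial}, which works directly at a crossing point, and the
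induction based on Proposition~\ref{P:blowup}.

Our proof is specific to surfaces, because Lemma~\ref{L:lattice} fails in higher
dimensions. We neither use nor reprove the criterion in arbitrary dimension
\cite[Theorem~4.4.2]{kedlaya1}, or the higher-dimensional resolution theorems of
\cite{kedlaya2, mochizuki2}.

\section{Differential modules over Laurent series fields}
\label{sec:fields}

In this section, we recall the one-variable theorem, add a parameter to it, and
extract the two invariants that we need.

\setcounter{theorem}{0}
\begin{convention}
Throughout, $k$ is an algebraically closed field of characteristic $0$.
A \emph{differential module} over a ring with two given commuting derivations is
a finite free module with commuting actions of these derivations, satisfying the
Leibniz rule. An element is \emph{horizontal} if both derivations kill it.
For $\phi$ in the ring, $E(\phi)$ is the module with one generator $v$ such that
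$\xi(v) = \xi(\phi)v$ for each derivation $\xi$.

We write bases as rows, and say that $\xi$ \emph{acts on $\be$ via} the matrix
$N$ if $\xi(\be) = \be N$. It then acts on another basis $\be G$ via
\begin{equation} \label{eq:gauge}
G^{-1}\bigl(N + \xi(G)G^{-1}\bigr)G.
\end{equation}
A \emph{lattice} in a vector space over a discretely valued field is the span of
a basis over the valuation ring.
\end{convention}

\subsection{Normal bases}

\begin{hypothesis}
Throughout \S\ref{sec:fields}, let $K$ be a field containing $k$, with a
$k$-linear derivation $\del$. We extend $\del$ to each finite extension $K'$ of
$K$, and then coefficientwise to $K'((x^{1/h}))$. Let $V$ be a differential
module of rank $d$ over $K((x))$ for the derivations $x\del_x$ and $\del$.
\end{hypothesis}

The following classical result concerns the action of $x\del_x$ alone.
See \cite{levelt}, and also \cite[\S 2.3]{andre}.

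\begin{theorem}[Hukuhara-Levelt-Turrittin] \label{T:HLT}
For some finite extension $K'$ of $K$ and some positive integer $h$, there is a
basis of $V \otimes K'((x^{1/h}))$ on which $x\del_x$ acts via
$x\del_x(\Phi) + C$, where $\Phi = \diag(\phi_1,\dots,\phi_d)$ has entries in
$x^{-1/h}K'[x^{-1/h}]$ and $C$ is a matrix over $K'$ commuting with $\Phi$.
\end{theorem}

\begin{defn}
Given such a basis, the \emph{block} of $\phi$ is the span of the basis vectors
for which $\phi_i = \phi$. The basis is \emph{normal} if moreover $\del$ acts on
it via $\del(\Phi) + C'$, with $C'$ a matrix over $K'$ commuting with $\Phi$.
In that case the projectors onto the blocks are horizontal.
\end{defn}

\begin{lemma} \label{L:normal}
\begin{enumerate}
\item[(a)]
Given two modules with bases as in Theorem~\ref{T:HLT}, any linear map between
them which commutes with $x\del_x$ carries the block of $\phi$ into the block of
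$\phi$.
\item[(b)]
For suitable $K'$ and $h$, the module $V \otimes K'((x^{1/h}))$ has a normal
basis.
\end{enumerate}
\end{lemma}
\begin{proof}
(Compare \cite[\S 2.5]{andre}.)
In (a), the component $H$ of the map from the block of $\psi$ to the block of
$\phi$ satisfies
\begin{equation} \label{eq:blocks}
x\del_x(\phi - \psi) H + x\del_x(H) + C_1 H - H C_2 = 0
\end{equation}
for some matrices $C_1, C_2$ over $K'$. If $\phi \neq \psi$ and $H \neq 0$, the
first term has smaller $x$-adic order than the others, which is impossible.

For (b), start from Theorem~\ref{T:HLT}. Enlarge $K'$ and put $C$ in Jordan form
within each block. By multiplying basis vectors by powers of $x^{1/h}$, we
arrange that no two eigenvalues of $C$ differ by a nonzero element of
$\frac1h\ZZ$. Write the matrix of $\del$ as $\del(\Phi) + C'$, where for now
$C' = \sum_n C'_n x^n$. Since the two actions commute,
\[
x\del_x(C') + [x\del_x(\Phi) + C, C'] = \del(C).
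\]
The components of $C'$ between distinct blocks satisfy \eqref{eq:blocks}, so they
vanish. For $n \neq 0$, the coefficient of $x^n$ now gives
$nC'_n + [C, C'_n] = 0$, whence $C'_n = 0$.
\end{proof}

\subsection{Leading terms}

\begin{defn}
By Lemma~\ref{L:normal}(a), the multiset $\{\phi_1,\dots,\phi_d\}$ depends only on
the action of $x\del_x$ on $V$. Its elements are the \emph{exponential factors}
of $V$. In particular it is Galois-stable over $K((x))$, so the product of its
nonzero elements lies in $K[x^{-1}]$. We define an integer $a(V) \geq 0$ (the
\emph{irregularity}) and an element $\sigma(V) \in K^\times$ by
\[
\prod_{\phi_i \neq 0} \phi_i = \sigma(V)\, x^{-a(V)} + (\text{higher powers of } x).
\]
If $a(V) = 0$, the product is empty and $\sigma(V) = 1$.
\end{defn}

\begin{remark} \label{R:leading}
We record some immediate consequences of uniqueness.
\begin{enumerate}
\item[(a)]
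The exponential factors of a direct sum are those of the summands. Those of
$\End(V)$ are the $\phi_i - \phi_j$. That of $E(\psi)$ is the polar part of
$\psi$, since the terms of positive order can be removed by exponentiation.
\item[(b)]
Extending $K$ changes neither $a(V)$ nor $\sigma(V)$.
\item[(c)]
If $x = bx_1$ with $b \in K^\times$, then $K((x_1)) = K((x))$ and
$x_1\del_{x_1} = x\del_x$. Using $x_1$ in place of $x$ therefore preserves $a(V)$
and multiplies $\sigma(V)$ by $b^{-a(V)}$.
\end{enumerate}
\end{remark}

\section{A criterion for good decompositions}
\label{sec:criterion}

In this section, we work at one point of the polar divisor, and give a sufficient
condition for a good decomposition in terms of the invariants $a$ and $\sigma$.

\subsection{Setup}

\begin{notation} \label{N:local}
Put $A = k\llbracket x,y\rrbracket$. Let $R$ be either $A[x^{-1}]$ (the
\emph{smooth case}) or $A[x^{-1},y^{-1}]$ (the \emph{crossing case}), with the
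derivations $\del_x, \del_y$. This ring is factorial of dimension one, hence a
principal ideal domain. We call the inverted variables \emph{polar}; the letters
$z$ and $z'$ always denote polar variables. The \emph{logarithmic derivations}
are $x\del_x, \del_y$ in the smooth case and $x\del_x, y\del_y$ in the crossing
case.

Let $R_h$ be obtained from $R$ by adjoining $h$-th roots of the polar variables;
it is a ring of the same kind as $R$. Put
\[
F_x = k((y))((x)), \qquad F_y = k((x))((y)), \qquad F_{z,h} = F_z[x^{1/h},y^{1/h}],
\]
and let $\gotho_z$ be the valuation ring of the $z$-adic valuation on $F_z$.
Let $M$ be a differential module over $R$, of rank $d$.
By Lemma~\ref{L:normal} and Puiseux's theorem, $M \otimes F_{z,h}$ has a normal
basis for all sufficiently divisible $h$.
\end{notation}

\begin{defn}
We say $M$ is \emph{regular} if it has a basis on which the logarithmic
derivations act via matrices over $A$. A \emph{good decomposition} of $M$ is an
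isomorphism
\[
M \cong \bigoplus_\alpha E(\phi_\alpha) \otimes \calR_\alpha,
\]
with $\phi_\alpha \in R$ and $\calR_\alpha$ regular, such that each $\phi_\alpha$
and each $\phi_\alpha - \phi_\beta$ either lies in $A$ or equals $ux^{-i}y^{-j}$
for some $u \in A^\times$ and $i,j \geq 0$. We say $M$ is \emph{potentially good}
if $M \otimes R_h$ has a good decomposition for some $h$. Since units of $A$ have
$h$-th roots, this does not depend on the choice of coordinates.
\end{defn}

\begin{defn} \label{D:mu}
Put $a_z = a(M \otimes F_z)$ and $\sigma_z = \sigma(M \otimes F_z)$. In the smooth
case, also put $a_y = 0$. Define
\[
\mu_x(M) = \ord_y(\sigma_x) + a_y,
\]
and in the crossing case $\mu_y(M) = \ord_x(\sigma_y) + a_x$.
These integers are additive in direct sums. Passing from $R$ to $R_h$ multiplies
them by $1$ in the smooth case and by $h$ in the crossing case.
\end{defn}

\begin{example} \label{exa:rank one}
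For $\psi \in R$, let $i,j \geq 0$ be minimal such that $g = x^iy^j\psi \in A$.
Then $\mu_x(E(\psi))$ equals $j$ if $i = 0$, and equals $\ord_y g(0,y)$ if $i>0$.
Thus $\mu_x(E(\psi)) \geq 0$, and equality implies $\psi \in A$ or
$g \in A^\times$.
\end{example}

\subsection{Lattices}

The next lemma is a form of the fact that reflexive sheaves on a smooth surface
are locally free.

\begin{lemma} \label{L:lattice}
For each polar variable $z$, let $\Lambda_z$ be a lattice in $M \otimes F_{z,h}$.
Let $L$ be the set of elements of $M$ lying in every $\Lambda_z$. Then $L$ is the
$A$-span of a basis of $M$. If $h=1$, this basis is also a basis of each
$\Lambda_z$.
\end{lemma}
\begin{proof}
Let $L_0$ be the $A$-span of any basis of $M$, and let $w$ be the product of the
polar variables. For $n$ large we have
$w^nL_0 \subseteq L \subseteq w^{-n}L_0$, so $L$ is a finite $A$-module which
spans $M$.

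Suppose that $yl = xl'$ with $l,l' \in L$. Then $l/x \in M$ lies in $\Lambda_x$,
because it equals $l'/y$ and $y \in \gotho_x^\times$. In the crossing case it also
lies in $\Lambda_y$, because $x \in \gotho_y^\times$. Hence $l \in xL$. This shows
that $L/xL$ is torsion-free, hence free, over $k\llbracket y\rrbracket$. Lifts of
a basis of $L/xL$ generate $L$ by Nakayama's lemma. They are independent, since a
nontrivial relation could be divided by a power of $x$ to give a nontrivial
relation modulo $x$.

Suppose $h=1$. Since $R[y^{-1}]$ is dense in $F_x$, the lattice $\Lambda_x$ has a
basis in $M[y^{-1}]$. Multiplying by a large power of $y$ moves this basis into
$L$, so $L$ spans $\Lambda_x$. The case of $\Lambda_y$ is symmetric.
\end{proof}

\subsection{The indicial equation}

We come to the key calculation.

\begin{prop} \label{P:indicial}
\begin{enumerate}
\item[(a)]
We have $\mu_z(M) \geq 0$ for each polar variable $z$.
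\item[(b)]
Suppose that $\mu_z(M) = 0$ for some polar variable $z$. Then for every polar
variable $z'$ and every $h$, each horizontal element of $M \otimes F_{z',h}$
belongs to $M \otimes R_h$.
\end{enumerate}
\end{prop}
\begin{proof}
We first treat the crossing case, taking $z = x$ by symmetry. We may replace $h$
by a multiple, and then $R$ by $R_h$. We may thus assume that $h=1$ and that
$M \otimes F_x$ and $M \otimes F_y$ have normal bases.
Fix $\lambda \in k \setminus \QQ$, and put
\[
\theta = x\del_x + \lambda y\del_y, \qquad \text{so that} \qquad
\theta(x^iy^j) = (i + \lambda j)x^iy^j.
\]

Let $\be = (e_1,\dots,e_d)$ be a normal basis of $M \otimes F_x$, and let
$s_i \geq 0$ be the order of the pole of $\phi_i$, so that $\sum_i s_i = a_x$.
Then $\theta$ acts on $\be$ via $\theta(\Phi)$ plus a matrix over $\gotho_x$.
Consequently, the lattices
\[
\Lambda_x = \bigoplus_i \gotho_x e_i \ \subseteq\
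\Lambda'_x = \bigoplus_i \gotho_x x^{-s_i}e_i
\]
satisfy $\theta(\Lambda_x) \subseteq \Lambda'_x$. Define
$\Lambda_y \subseteq \Lambda'_y$ similarly from a normal basis of
$M \otimes F_y$. Lemma~\ref{L:lattice} produces free $A$-modules
$L \subseteq L'$ with $\theta(L) \subseteq L'$. Choose bases $\bv, \bv'$ of
$L, L'$, and define matrices $P, Q$ over $A$ and a polynomial $\chi$ by
\[
\bv = \bv'Q, \qquad \theta(\bv) = \bv'P, \qquad \chi(T) = \det(TQ+P) \in A[T].
\]

We now compute $\chi$ modulo $x$. The determinant of $Q$ is a unit of $R$, and
$\Lambda'_x/\Lambda_x$ and $\Lambda'_y/\Lambda_y$ have lengths $a_x$ and $a_y$.
Hence $\det(Q) = ux^{a_x}y^{a_y}$ with $u \in A^\times$. Since $\bv$ and $\be$ are
both bases of $\Lambda_x$, formula \eqref{eq:gauge} shows that $Q^{-1}P$ is
conjugate to $\theta(\Phi) + H$ for some matrix $H$ over $\gotho_x$. Therefore
\[
\chi(T) = u\,y^{a_y}\det\Bigl(\diag(x^{s_1},\dots,x^{s_d})\,\bigl(T + \theta(\Phi) + H\bigr)\Bigr).
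\]
Set $x=0$ in the last matrix. A row with $s_i>0$ retains only its diagonal entry
$\gamma_i = (x^{s_i}\theta(\phi_i))|_{x=0}$. Expanding along these rows leaves a
monic polynomial in $T$. Since $-s_i + \lambda j \neq 0$ for all $j \in \ZZ$, the
series $\gamma_i$ has the same $y$-adic order as the leading coefficient of
$\phi_i$. Thus the leading coefficient of
$\chi(T)|_{x=0} \in k\llbracket y\rrbracket[T]$ has $y$-adic order
\[
a_y + \sum_{s_i>0}\ord_y(\gamma_i) = a_y + \ord_y(\sigma_x) = \mu_x(M).
\]
This proves (a). It also shows that if $\mu_x(M) = 0$, then the
\emph{indicial polynomial} $\chi_0(T) = \det(TQ_0 + P_0)$ is nonzero, where
$P_0, Q_0$ are the constant terms of $P, Q$.

For (b), let $\bv f$ be horizontal, where
$f = \sum_{i,j} f_{ij}x^iy^j \in F_{z'}^d$ with $f_{ij} \in k^d$. Then
\begin{equation} \label{eq:horizontal}
Q\,\theta(f) + Pf = 0.
\end{equation}
Give the support $\Sigma = \{(i,j): f_{ij} \neq 0\}$ the componentwise partial
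order. Since $\Sigma$ is well-ordered for one of the two lexicographic orders,
each element of $\Sigma$ lies above a minimal one. If $(i,j)$ is minimal, the
coefficient of $x^iy^j$ in \eqref{eq:horizontal} reads
\[
\bigl((i + \lambda j)Q_0 + P_0\bigr)f_{ij} = 0,
\]
so $i + \lambda j$ is a root of $\chi_0$. As $\lambda$ is irrational, there are at
most $d$ minimal elements. Hence $\Sigma$ is bounded below in both coordinates,
which means that $f \in R^d$.

In the smooth case, we apply the above to $M[y^{-1}]$. Solving recursively in
powers of $y$ gives a basis of $M \otimes k((x))\llbracket y\rrbracket$ killed by
$\del_y$. Hence $M[y^{-1}]$ has $a_y = 0$, and $\mu_x(M[y^{-1}]) = \mu_x(M)$.
This gives (a). In (b), it shows that the coordinates $f$ of a horizontal element
in a basis of $M$ lie in $R_h[y^{\pm 1/h}]$. Write $f = \sum_j f_jy^j$ with
$f_j \in k((x^{1/h}))^d$. We have $\del_y(f) + Nf = 0$ for some matrix $N$ over
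$R$. If there were a least $j \notin \ZZ_{\geq 0}$ with $f_j \neq 0$, the
coefficient of $y^{j-1}$ would give $jf_j = 0$, a contradiction.
Hence $f \in R_h^d$.
\end{proof}

\subsection{Good decompositions}

\begin{theorem} \label{T:criterion}
If $\mu_z(M \oplus \End(M)) = 0$ for some polar variable $z$, then $M$ is
potentially good.
\end{theorem}
\begin{proof}
Choose $h$ so that each $M \otimes F_{z',h}$ has a normal basis. The projectors
onto the blocks are horizontal elements of $\End(M) \otimes F_{z',h}$. By
Proposition~\ref{P:indicial}(b) applied to $M \oplus \End(M)$, they are
endomorphisms of $M \otimes R_h$. In the crossing case, the projectors for $x$
commute with those for $y$ by Lemma~\ref{L:normal}(a). After replacing $R$ by
$R_h$, we thus have a decomposition $M = \bigoplus_\alpha M_\alpha$ into nonzero
summands such that each $M_\alpha \otimes F_{z'}$ has only one exponential factor
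$\psi_{\alpha,z'}$, up to multiplicity. The $M_\alpha$ are free because $R$ is a
principal ideal domain.

Choose a basis of $M_\alpha$. Let $t_x, t_y \in R$ be the traces of the matrices
of $x\del_x, y\del_y$, divided by $\rank(M_\alpha)$. Since the actions commute,
$y\del_y(t_x) = x\del_x(t_y)$. Termwise integration gives $\phi_\alpha \in R$ with
\[
x\del_x(\phi_\alpha) - t_x \in k, \qquad y\del_y(\phi_\alpha) - t_y \in k.
\]
By \eqref{eq:gauge}, a change of basis $G$ alters the trace for $z'\del_{z'}$ by
$z'\del_{z'}(\det G)/\det G$, which has no pole in $z'$. Comparing with a normal
basis, we find that $\psi_{\alpha,z'}$ is the polar part of $\phi_\alpha$ in $z'$.

Put $\calR_\alpha = E(-\phi_\alpha) \otimes M_\alpha$. Since
$\psi_{\alpha,z'} - \phi_\alpha$ has no pole in $z'$, a normal basis for
$M_\alpha$ along $z'$ spans a lattice for $\calR_\alpha$ which is stable under
both logarithmic derivations. Applying Lemma~\ref{L:lattice} to these lattices
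shows that $\calR_\alpha$ is regular.

Finally, by Remark~\ref{R:leading}(a), the integer $\mu_z(M \oplus \End(M))$ is a
linear combination with positive coefficients of the $\mu_z(E(\phi_\alpha))$ and
the $\mu_z(E(\phi_\alpha - \phi_\beta))$. By Example~\ref{exa:rank one}, all of
these vanish, and the decomposition
$M \cong \bigoplus_\alpha E(\phi_\alpha) \otimes \calR_\alpha$ is good.
\end{proof}

\section{Good formal structures on surfaces}
\label{sec:surfaces}

In this section, we show that the criterion can be met by blowing up, and deduce
the global theorem. The setting is that of \cite[\S 6]{kedlaya1}.

\setcounter{theorem}{0}
\begin{hypothesis} \label{H:geometric}
Throughout \S\ref{sec:surfaces}, let $X$ be either a smooth algebraic surface over
$k$, or a smooth complex analytic surface (with $k = \CC$). Let $Z$ be a normal
crossings divisor on $X$. Let $\calZ$ be a stratification of $Z$ by finitely many
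locally closed subsets in the algebraic case, and the trivial stratification in
the analytic case. By a \emph{discrete} set we mean a finite set in the algebraic
case, and a locally finite set in the analytic case.
\end{hypothesis}

\subsection{Formal connections}

\begin{defn}
For $Y$ a stratum, let $\calO_{\widehat{X|Y}}$ be the sheaf of formal functions
along $Y$. A \emph{$\nabla$-module} $\calE$ over $\calO_{\widehat{X|\calZ}}(*Z)$
consists of a coherent $\calO_{\widehat{X|Y}}(*Z)$-module with a flat connection
for each stratum $Y$.
\end{defn}

\begin{remark}
Such a module is locally free. Indeed, the stalks of
$\calO_{\widehat{X|Y}}(*Z)$ are principal ideal domains, being proper
localizations of regular local rings of dimension two. The annihilator of the
torsion in a stalk of $\calE$ is a nonzero ideal stable under differentiation.
It is the unit ideal, since some derivative of any nonzero power series is a unit.

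For $p \in Z$, local coordinates identify $\widehat{\calO}_{X,p}(*Z)$ with one of
the rings $R$ of Notation~\ref{N:local}. We write $\widehat{\calE}_p$ for the
differential module over this ring induced by $\calE$.
\end{remark}

\begin{defn}
A \emph{good elementary local model} of $\calE$ along a stratum $Y$ is an
isomorphism $\calE|_Y \cong \bigoplus_\alpha E(\phi_\alpha) \otimes \calR_\alpha$,
for some sections $\phi_\alpha$ of $\calO_{\widehat{X|Y}}(*Z)$, with the following
properties.
\begin{enumerate}
\item[(a)]
Each $\calR_\alpha$ comes from a locally free $\calO_{\widehat{X|Y}}$-module with
a flat connection having logarithmic poles along $Z$.
\item[(b)]
Each $\phi_\alpha$ and each $\phi_\alpha - \phi_\beta$ either is a section of
$\calO_{\widehat{X|Y}}$, or has anti-effective divisor supported on $Z$.
\end{enumerate}
We say $\calE$ has a \emph{good formal structure at $p \in Z$} if, on some finite
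cover of a neighborhood of $p$ ramified only along $Z$, it acquires such a model
along the stratum through a preimage of $p$. If this holds for all $p \in Z$, we
say $\calE$ has a \emph{good formal structure}.
\end{defn}

\subsection{The effect of one blowup}

\begin{defn}
For $M$ a differential module over $R$, put
\[
c(M) = \sum_{z \text{ polar}} a_z\,\mu_z(M).
\]
This is a nonnegative integer by Proposition~\ref{P:indicial}(a).
\end{defn}

\begin{notation}
Let $M$ be a differential module over $R = \widehat{\calO}_{X,p}(*Z)$. Blow up
$p$, and replace $Z$ by its inverse image. The exceptional curve $D$ is a
projective line with coordinate $t = y/x$. At $q \in D$ we use the coordinates
$(x, t-q)$ if $q \neq \infty$, and $(t^{-1}, y)$ if $q = \infty$. The strict
transform of $x=0$ meets $D$ at $\infty$, and that of $y=0$ meets $D$ at $0$.
Let $M_q$ be the pullback of $M$ at $q$. Let $\mu_D(M_q)$ be its invariant $\mu$
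for the polar variable defining $D$.
\end{notation}

The following identity has the shape of Max Noether's formula for intersection
multiplicities of plane curves.

\begin{prop} \label{P:blowup}
Put $\delta = \sum_{q \in D} \mu_D(M_q)$. Then
\[
\sum_{q \in D} c(M_q) = c(M) - \delta^2,
\]
and both sums have only finitely many nonzero terms.
\end{prop}
\begin{proof}
The substitution $y = tx$ embeds $R$ into $k(t)((x))$. Let $a_D$ and
$\sigma_D \in k(t)^\times$ be the invariants of $M \otimes k(t)((x))$.
We use Remark~\ref{R:leading}(b),(c) throughout.

At $q = \infty$, the strict transform of $x=0$ has equation $x_1 = 0$, where
$x = yx_1$. Along it, the irregularity is still $a_x$ and the leading coefficient
is $\sigma_xy^{-a_x}$. Its invariant $\mu$ is therefore
\[
\ord_y(\sigma_x) - a_x + a_D = \mu_x(M) - (a_x + a_y - a_D).
\]
In the crossing case, the symmetric statement holds for the strict transform of
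$y=0$.

Along $D$, the leading coefficient at $q \neq \infty$ is $\sigma_D$. At
$q = \infty$ it is $\sigma_Dt^{a_D}$, since $x = t^{-1}y$. Hence
\[
\mu_D(M_q) = \ord_q(\sigma_D) +
\begin{cases}
0 & q \neq 0, \infty \\
a_y & q = 0 \\
a_x - a_D & q = \infty.
\end{cases}
\]
Since $\sum_q \ord_q(\sigma_D) = 0$, we get $\delta = a_x + a_y - a_D$. Therefore
\[
\sum_{q \in D} c(M_q) = a_D\,\delta + \sum_{z \text{ polar}} a_z\bigl(\mu_z(M) - \delta\bigr)
= c(M) - \delta^2. \qedhere
\]
\end{proof}

\subsection{The main local theorem}

\begin{theorem} \label{T:local}
Let $M$ be a differential module over $R = \widehat{\calO}_{X,p}(*Z)$, and put
$W = M \oplus \End(M)$. There is a sequence of at most $c(W)$ blowups of points
over $p$, after which the pullback of $M$ is potentially good at every point over
$p$.
\end{theorem}
\begin{proof}
We induct on $c(W)$. If some $\mu_z(W)$ vanishes, no blowup is needed by
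Theorem~\ref{T:criterion}. Otherwise, the irregularities $a_z$ of $W$ are not all
zero, as that would give $\sigma_z = 1$ and $\mu_z(W) = 0$. Thus $c(W) \geq 1$.

Blow up $p$ and apply Proposition~\ref{P:blowup} to $W$, noting that
$W_q = M_q \oplus \End(M_q)$. If $\delta = 0$, the nonnegative integers
$\mu_D(W_q)$ all vanish, so every $M_q$ is potentially good by
Theorem~\ref{T:criterion}. If $\delta \neq 0$, then
$\sum_q c(W_q) \leq c(W) - 1$. The induction hypothesis applies at each $q$, and
at most $c(W) - 1$ further blowups are needed in all.
\end{proof}

\begin{example}
The bound can be attained. For $M = E(y/x^n)$ in the smooth case, with $n \geq 1$,
we have $c(W) = n$. This module is not potentially good, and blowing up produces
the same example at $q=0$ with $n-1$ in place of $n$. Hence $n$ blowups are
necessary.
\end{example}

\subsection{General points of the divisor}

To globalize, we must check that the one-variable decomposition spreads out along
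the divisor. This is known (see \cite[Th\'eor\`emes~I.2.3.1, I.2.3.2]{sabbah}),
but it also follows from Proposition~\ref{P:indicial}.

\begin{prop} \label{P:generic}
Let $\calE$ be a $\nabla$-module over $\calO_{\widehat{X|\calZ}}(*Z)$. There is a
discrete subset $S(\calE)$ of $Z$ such that for all $q \in Z \setminus S(\calE)$,
the module $\widehat{\calE}_q$ is potentially good and $\calE$ has a good formal
structure at $q$.
\end{prop}
\begin{proof}
Consider connected curves $U$ contained in a stratum, with the following
properties: near $U$ there are coordinates $x,y$ (\'etale coordinates in the
algebraic case) in which $U$ is given by $x=0$ and $Z$ by $x=0$ or $xy=0$, and
$\calE$ has a basis whose connection matrices have poles of bounded order.
In the algebraic case we take $U$ affine; finitely many such curves cover all but
finitely many points of $Z$. In the analytic case we take $U$ to be a disc; every
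point of $Z$, including each crossing point, has a neighborhood in $Z$ which is
the union of one or two such discs. It thus suffices to prove the assertions
outside a discrete subset of a given $U$.

Let $K$ be the field of rational, respectively meromorphic, functions on $U$, with
the derivation $\del_y$. Expanding the connection matrices in powers of $x$ gives
a differential module $V$ over $K((x))$. Choose a normal basis over
$K'((x^{1/h}))$, where $K' = K[T]/(g)$ with $g$ monic. Let $\phi_\alpha$ be the
distinct exponential factors, and let $\pi_\alpha$ be the projectors onto their
blocks. The lattice $\Lambda$ spanned by the normal basis is stable under the
operators
\begin{equation} \label{eq:operators}
\pi_\alpha, \qquad
x\del_x - \sum_\alpha x\del_x(\phi_\alpha)\pi_\alpha, \qquad
\del_y - \sum_\alpha \del_y(\phi_\alpha)\pi_\alpha.
\end{equation}
Express the normal basis in terms of the basis of $\calE$, and truncate the series
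at a high power of $x$. This gives a basis $\bv$ of $\Lambda$ whose transition
matrix $G$ has entries in $K'[x^{\pm 1/h}]$.

The following conditions hold on the complement $U^\circ$ of some discrete subset
of $U$.
\begin{enumerate}
\item[(i)]
There is no crossing point of $Z$, and no zero or pole of
$\sigma(V \oplus \End(V))$.
\item[(ii)]
The polynomial $g$ has regular coefficients and invertible discriminant. It thus
defines a finite unramified cover $U' \to U^\circ$; put $B = \calO(U')$.
\item[(iii)]
The finitely many nonzero coefficients of the $\phi_\alpha$, of the
$\phi_\alpha - \phi_\beta$, of the entries of $G$, and of $\det(G)$ are units of
$B$. In particular, $G$ is invertible over $B((x^{1/h}))$.
\end{enumerate}

Let $q \in U^\circ$. By (i) and Remark~\ref{R:leading}(b), we have
$\mu_x(\widehat{\calE}_q \oplus \End(\widehat{\calE}_q)) = 0$, so
$\widehat{\calE}_q$ is potentially good by Theorem~\ref{T:criterion}.
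Moreover, Laurent expansion at any point $q' \in U'$ above $q$ turns $\pi_\alpha$
into a horizontal element of $\End(\widehat{\calE}_q) \otimes F_{x,h}$.
By Proposition~\ref{P:indicial}(b), no coefficient of the matrix of $\pi_\alpha$
in the basis of $\calE$ has a pole at $q'$. This matrix therefore has entries in
$B((x^{1/h}))$.

By (iii), the operators \eqref{eq:operators} act on $\bv$ via matrices over
$B((x^{1/h}))$. Since they preserve $\Lambda$, these matrices have entries in
$B\llbracket x^{1/h}\rrbracket$. Let $\calL$ be the free
$\calO_{U'}\llbracket x^{1/h}\rrbracket$-module on $\bv$. It is the direct sum of
the locally free modules $\pi_\alpha\calL$, and $\nabla - d\phi_\alpha$ is
logarithmic on $\pi_\alpha\calL$. By (iii) again, this is a good elementary local
model. To realize it on a finite cover of a neighborhood of $q$ in $X$, lift the
coefficients of $g$ to that neighborhood, then adjoin $x^{1/h}$ and a root of the
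lifted polynomial.
\end{proof}

\subsection{The main global theorem}

We now obtain \cite[Theorem~6.4.1]{kedlaya1}.

\begin{theorem} \label{T:global}
Let $X$ be a smooth algebraic or complex analytic surface, with $Z$ and $\calZ$ as
in Hypothesis~\ref{H:geometric}. Let $\calE$ be a $\nabla$-module over
$\calO_{\widehat{X|\calZ}}(*Z)$. Then there is a composition $f: X' \to X$ of point
blowups, finite in the algebraic case and locally finite in the analytic case,
with the following property. The surface $X'$ is smooth, $Z' = f^{-1}(Z)$ is a
normal crossings divisor, and for some refinement $\calZ'$ of the pullback of
$\calZ$, the restriction of $f^*\calE$ to $\calO_{\widehat{X'|\calZ'}}(*Z')$ has a
good formal structure.
\end{theorem}
\begin{proof}
Blowing up a point of $Z$ preserves smoothness and normal crossings. By first
blowing up the crossing points, we may assume that the components of $Z$ are
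smooth; this too persists under further blowups.

Apply Theorem~\ref{T:local} to $\widehat{\calE}_p$ for each $p$ in the discrete set
$S(\calE)$ of Proposition~\ref{P:generic}. This gives $f: X' \to X$ of the required
form, such that $f^*\calE$ is potentially good at every point of $Z'$.

Now apply Proposition~\ref{P:generic} to $f^*\calE$ with the pullback
stratification, and form $\calZ'$ by making each point of $S(f^*\calE)$ a stratum
of its own. Near any other point the stratification is unchanged, so there is a
good formal structure at that point. At a point of $S(f^*\calE)$, we have a good
decomposition over some $R_h$. This is a good elementary local model along the
one-point stratum, on the cover obtained by extracting $h$-th roots of local
equations of the components of $Z'$.
\end{proof}

\begin{remark}
For a convergent connection, Sabbah's formulation asks for convergent
$\phi_\alpha$. As explained in \cite[Remark~6.2.5]{kedlaya1}, this follows from
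Theorem~\ref{T:global} by \cite[Proposition~I.2.4.1]{sabbah}.
\end{remark}

\begin{remark}
Esnault and Langer predicted that the number of blowups can be controlled by the
rank and the irregularity; see the introduction of \cite{hu-teyssier}.
For algebraic connections on projective varieties of any dimension, Mochizuki
\cite{mochizuki3} obtains bounded families of resolutions using wild harmonic
bundles. On surfaces, Theorem~\ref{T:local} gives an explicit bound which also
applies to formal connections, and which depends only on the exponential factors
along the branches of $Z$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{andre}
Y. Andr\'e, Structure des connexions m\'eromorphes formelles de plusieurs
variables et semi-continuit\'e de l'irr\'egularit\'e,
\textit{Invent. Math.} \textbf{170} (2007), 147--198.

\bibitem{deligne}
P. Deligne, \textit{\'Equations diff\'erentielles \`a points singuliers
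r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{hu-teyssier}
H. Hu and J.-B. Teyssier, Cohomological boundedness for flat bundles on surfaces
and applications, arXiv:2204.14230.

\bibitem{kato}
K. Kato, Class field theory, $\mathcal{D}$-modules, and ramification on higher
dimensional schemes, part I, \textit{Amer. J. Math.} \textbf{116} (1994),
757--784.

\bibitem{kedlaya1}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, I:
Surfaces, \textit{Duke Math. J.} \textbf{154} (2010), 343--418; arXiv:0811.0190.

\bibitem{kedlaya2}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, II:
Excellent schemes, \textit{J. Amer. Math. Soc.} \textbf{24} (2011), 183--229.

\bibitem{kedlaya3}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, III:
Irregularity and turning loci, arXiv:1308.5259.

\bibitem{kedlaya-xiao}
K.S. Kedlaya and L. Xiao, Differential modules on $p$-adic polyannuli,
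\textit{J. Inst. Math. Jussieu} \textbf{9} (2010), 155--201.

\bibitem{levelt}
A.H.M. Levelt, Jordan decomposition for a class of singular differential
operators, \textit{Ark. Mat.} \textbf{13} (1975), 1--27.

\bibitem{malgrange}
B. Malgrange, Connexions m\'eromorphes, II: Le r\'eseau canonique,
\textit{Invent. Math.} \textbf{124} (1996), 367--387.

\bibitem{mochizuki1}
T. Mochizuki, Good formal structure for meromorphic flat connections on smooth
projective surfaces, arXiv:0803.1346.

\bibitem{mochizuki2}
T. Mochizuki, \textit{Wild harmonic bundles and wild pure twistor $D$-modules},
Ast\'erisque \textbf{340} (2011).

\bibitem{mochizuki3}
T. Mochizuki, Algebraic integrable connections with bounded irregularity,
arXiv:2603.02750.

\bibitem{sabbah}
C. Sabbah, \textit{\'Equations diff\'erentielles \`a points singuliers
irr\'eguliers et ph\'enom\`ene de Stokes en dimension $2$},
Ast\'erisque \textbf{263} (2000).

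\end{thebibliography}

\end{document}
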